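# Bounded realization and uniform squeezing of the Grauert domains of symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burns, Halverscheid and Hind proved that the maximal Grauert domain, or crown, of a Riemannian symmetric space of noncompact type is Stein. We prove that the crown and all its invariant Stein subdomains are biholomorphic to bounded domains in $\mathbb C^n$, and that they are uniformly squeezing with a constant depending only on $n$. They are Carathéodory complete, which answers questions of Burns–Halverscheid–Hind and of Vitali. We determine their invariant metrics and Bergman kernels up to dimensional constants, and we show that their quotients by arbitrary discrete subgroups of $G$ are Stein.

## 1. Introduction

Let $M=G/K$ be a Riemannian symmetric space of noncompact type, possibly reducible, of dimension $n$ and rank $r$. We take $G$ connected, without compact factors, and contained in its simply connected complexification $G_{\mathbb C}$. Let $\mathfrak g=\mathfrak k+\mathfrak p$ be the Cartan decomposition and $\theta$ the Cartan involution. Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, with restricted root system $\Sigma$ and Weyl group $W$. Write $o$ for the base point of $G_{\mathbb C}/K_{\mathbb C}$, and put
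$$\Omega=\{H\in\mathfrak a:|\alpha(H)|<\pi/2\text{ for all }\alpha\in\Sigma\},\qquad \Xi(\omega)=G\exp(i\omega)\,o\quad(\omega\subset\Omega).$$
The domain $\Xi=\Xi(\Omega)$ is the *crown* of Akhiezer and Gindikin [AG].

Throughout, **$\omega\subset\Omega$ is nonempty, open, convex and $W$-invariant, and $D=\Xi(\omega)$.** We assume no regularity of $\partial\omega$. These domains are exactly the $G$-invariant Stein subdomains of $\Xi$ [GK, GI]. They include the crown and all Grauert tubes over $M$.

### Previous results

* Burns, Halverscheid and Hind [BHH] proved that $\Xi$ is the maximal Grauert domain of $M$, and that it is Stein and Kobayashi hyperbolic. See [Ba, Hu] for another proof of Steinness.
* Gindikin and Krötz [GK] proved that every $D$ is Stein.
* Fels and Huckleberry [FH] characterized $\Xi$ as a maximal invariant Stein hyperbolic domain. They also identified it with the cycle space of a flag domain, apart from well-understood exceptions.
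* Kan [Ka, Theorem 5.2] proved that Grauert tubes of less than maximal radius are complete hyperbolic.
* Vitali [Vi] proved that $\Xi$ is taut. She also proved that $\Gamma\backslash\Xi$ is Stein when $\Gamma$ is cyclic or is a discrete nilpotent subgroup of the Iwasawa group $NA$. The cocompact case is in [BHH].

Complete hyperbolicity is left open in [BHH, §6]. Vitali writes: "It seems not to be known whether all crown domains are complete Kobayashi hyperbolic."

The Iwasawa decomposition realizes $\Xi$ as an unbounded domain in $\mathbb C^n$. Bounded realizations are available in special cases, notably when $D$ is Hermitian symmetric [BHH, KS2]. Uniform squeezing, introduced in [LSY, Ye], is known for bounded homogeneous domains and for bounded convex and $\mathbb C$-convex domains [Ye, KZ, NA]. I know of no such model for a general $D$.

### New results

Let $\mathbb B^n$ be the unit ball of $\mathbb C^n$ and $\Delta$ the unit disc.

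**Theorem A.** *For every $p\in D$ there is an injective holomorphic map $\Phi_p:D\to\mathbb C^n$ with $\Phi_p(p)=0$ and*
$$(20000\,n)^{-n}\,\mathbb B^n\subset\Phi_p(D)\subset\mathbb B^n .$$
*Moreover, $D$ is hyperconvex, and it is complete for the Carathéodory distance and hence for the Kobayashi distance.*

The constant is not optimized. It must tend to zero with $n$, because polydiscs of even dimension are crowns and their best constant is $n^{-1/2}$ [Al].

The second theorem needs some notation. For $\gamma\in\Sigma$ let $\gamma^\vee\in\mathfrak a$ be the coroot, so that $\gamma(\gamma^\vee)=2$. Give the root space $\mathfrak g_\gamma$ the norm
$$|X|^2=-\tfrac12\langle\gamma,\gamma\rangle B(X,\theta X),$$
where $B$ is the Killing form. A unit vector $X$ then satisfies $[X,-\theta X]=\gamma^\vee$.

For $H\in\omega$, the segment $\omega\cap(H+\mathbb R\gamma^\vee)$ is invariant under the reflection in $\gamma$. So $\gamma$ maps it bijectively onto an interval $(-R_\gamma(H),R_\gamma(H))$, with $R_\gamma(H)\le\pi/2$. The function $R_\gamma$ is concave, hence continuous, and it is constant on each such segment. Put
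$$\rho_\gamma(H)=\sqrt{\sin^2R_\gamma(H)-\sin^2\gamma(H)},\qquad \omega_H=(\omega-H)\cap(H-\omega).$$
Let $\|\cdot\|_H$ be the norm on $\mathfrak a$ with open unit ball $\omega_H$.

Let $\nu$ be the $G_{\mathbb C}$-invariant holomorphic $n$-form extending the volume form of the Killing metric on $M$. Let $\kappa$ be the Bergman kernel of $D$ on the diagonal, for the measure $|\nu\wedge\bar\nu|$. Fix a positive system $\Sigma^+$. Every $G$-orbit in $D$ contains a point $\exp(iH)o$ with $H\in\omega$ dominant. The symbol $\asymp$ means comparability up to constants depending only on $n$.

**Theorem B.** *The Bergman metric of $D$ is complete, and $D$ has a complete Kähler–Einstein metric of Ricci curvature $-1$. Let $p=\exp(iH)o$ with $H\in\omega$ dominant. Let $\xi\in T_pD$ be the value at $p$ of the vector field generated by $Y+\sum_{\gamma\in\Sigma^+}X_\gamma$, where $Y\in\mathfrak a_{\mathbb C}$ and $X_\gamma\in(\mathfrak g_\gamma)_{\mathbb C}$. Then the Carathéodory, Kobayashi, Bergman and Kähler–Einstein lengths of $\xi$ are all*
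$$\asymp\ \|\operatorname{Re}Y\|_H+\|\operatorname{Im}Y\|_H+\sum_{\gamma\in\Sigma^+}\frac{|X_\gamma|}{\rho_\gamma(H)} .$$
*Furthermore,*
$$\kappa(p)\asymp\operatorname{vol}(\omega_H)^{-2}\prod_{\gamma\in\Sigma^+}\rho_\gamma(H)^{-2\dim\mathfrak g_\gamma}.$$

**Theorem C.** *For every discrete subgroup $\Gamma\subset G$, the quotient $\Gamma\backslash D$ is a Stein space.*

### Method

We pass from $\Sigma^+$ to $-\Sigma^+$ one wall at a time, as in the Gindikin–Karpelevich computation of the $c$-function. This gives global triangular coordinates on $D$, each obeying a rank-one inequality (§§3–4). A square-root construction makes each coordinate bounded, with a derivative of the right size, and keeps the system injective (§5). The Jacobians of the resulting charts have bounded argument (§6). This forces their images to contain balls of a definite size (§7).

## 2. Structural results used

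**Fact 1** ([AG]; see [BHH, §2]). *The map $[g,Y]\mapsto g\exp(iY)o$ is a diffeomorphism from $G\times_K\operatorname{Ad}(K)\Omega$ onto the open set $\Xi$.*

Thus $D$ is a connected open set containing $M$ as a maximal totally real submanifold. There is also a smooth $G$-equivariant projection $\pi:D\to M$.

**Fact 2** (complex Iwasawa decomposition [KS1, Hu, Ma]; complex convexity theorem [GK, Theorem A]). *Let $N$ be the unipotent group of any positive system. The map $(\mathbf n,h)\mapsto\mathbf n\exp(h)o$ is a biholomorphism from $N_{\mathbb C}\times(\mathfrak a+i\Omega)$ onto an open set containing $\Xi$. Writing $z=\mathbf n(z)\exp(h(z))o$, one has*
$$\operatorname{Im}h(g\exp(iH)o)\in\operatorname{conv}(WH)\qquad(g\in G,\ H\in\Omega).$$

In particular, $\operatorname{Im}h(D)\subset\omega$.

**Fact 3** (rank-one Iwasawa formula [He, Ch. IX, Theorem 3.8], in our normalization). *Let $\beta\in\Sigma$ with $2\beta\notin\Sigma$, and let $Y_\beta=\exp(\mathfrak g_{\beta/2}+\mathfrak g_\beta)$, where $\mathfrak g_{\beta/2}$ may be zero. Let $v\in\mathfrak g_{\beta/2}$, $x\in\mathfrak g_\beta$, $h\in\mathfrak a$ and $a=e^{\beta(h)}$. Then*
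$$\exp(v+x)\exp(h)o=y'\exp(h')o,$$
*where $y'\in\theta Y_\beta$, $h'-h\in\mathbb R\beta^\vee$, and*
$$e^{\beta(h')}=\frac{(a+|v|^2)^2+|x|^2}{a}.$$

Logarithms and fractional powers below are principal branches. For $x$ in the complexification of a Euclidean space, $x^2$ denotes the complex bilinear square.

## 3. A lemma on sectors

For $0<R\le\pi/2$ let $S_R=\{w\ne0:|\arg w|<R\}$. For a Euclidean space $U$ put
$$T_R(U)=\{(a,x)\in S_R\times U_{\mathbb C}:\ |\operatorname{Im}x|^2<|a|^2(\sin^2R-\sin^2\arg a)\}.$$

**Lemma 1.** *Let $a\in S_R$, and let $U,V$ be Euclidean spaces.*

(a) *$(a,x)\in T_R(U)$ if and only if $(a^2+(x-t)^2)/a\in S_R$ for all $t\in U$.*

(b) *Let $v\in V_{\mathbb C}$. Suppose that for each $u\in V$ there is $x_u\in U_{\mathbb C}$ with*
$$\frac{(a+(v-u)^2)^2+(x_u-t)^2}{a}\in S_R\quad\text{for all }t\in U .$$
*Then $(\sqrt a,v)\in T_{R/2}(V)$ and $(a+v^2,x_0)\in T_R(U)$.*

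*Proof.* For $0<\varphi<\pi$, completing the square gives
$$\min_{t\in U}\operatorname{Im}\big(e^{i\varphi}(x-t)^2\big)=-|\operatorname{Im}x|^2/\sin\varphi .$$
Also, $w\in S_R$ if and only if $\operatorname{Im}(e^{iR}w)>0$ and $\operatorname{Im}(e^{iR}\bar w)>0$.

Let $s=\arg a$, and let $b=|b|e^{i\tau}$ be any complex number. Apply the minimum formula to $x$ with $\varphi=R-s$, and to $\bar x$ with $\varphi=R+s$. Using
$$\sin\varphi\,\sin(\varphi\pm2\tau)=\sin^2(\varphi\pm\tau)-\sin^2\tau,$$
we find that $(b^2+(x-t)^2)/a\in S_R$ for all $t\in U$ if and only if
$$|\operatorname{Im}x|^2<|b|^2\big(\sin^2(R\pm(s-\tau))-\sin^2\tau\big)\quad\text{for both signs.}\tag{1}$$
Taking $b=a$ proves (a).

For (b), we may assume $V\neq0$, since otherwise it reduces to (a). Put $b_u=a+(v-u)^2$. Condition (1) holds for $(b_u,x_u)$, hence also for $(b_u,0)$. So $b_u^2/a\in S_R$, that is,
$$b_u/\sqrt a\in S_{R/2}\cup(-S_{R/2}).$$
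As $|u|\to\infty$, the argument of $b_u/\sqrt a$ tends to $-s/2$. Since $V$ is connected, $b_u/\sqrt a\in S_{R/2}$ for all $u$. Part (a) now gives $(\sqrt a,v)\in T_{R/2}(V)$.

Let $\tau=\arg b_0$. We have shown that $|\tau-s/2|<R/2$. Hence $|\tau|<R$ and $|s-\tau|<R$. One of the two angles in (1) is $R-|s-\tau|$, which lies in $(0,R]$. Therefore $(b_0,x_0)\in T_R(U)$. ∎

## 4. Triangular coordinates

For $\gamma\in\Sigma$ define the open set
$$\mathcal T_\gamma=\{(k,x)\in\mathfrak a_{\mathbb C}\times\mathbb C:\ \operatorname{Im}k\in\omega,\ |\operatorname{Im}x|<|e^{\gamma(k)}|\,\rho_\gamma(\operatorname{Im}k)\}.$$
Let $h$ be the map of Fact 2 for $\Sigma^+$. Elements of $\mathfrak g$ act on functions by $Xf(z)=\frac d{d\tau}f(\exp(\tau X)z)|_{\tau=0}$.

**Proposition 2.** *There are vectors $X_j\in\mathfrak g_{\gamma_j}$, for $r<j\le n$, which together form orthonormal bases of all the positive root spaces, and holomorphic maps $(k_j,x_j):D\to\mathcal T_{\gamma_j}$, with the following properties.*

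1. *The value $k_j(z)$ is determined by $h(z)$ and the $x_{j'}(z)$ with $j'<j$.*
2. *The map $(h,x_{r+1},\dots,x_n)$ is injective on $D$.*
3. *$X_jh=0$ for all $j$. For $j'\ge j$, one has $X_{j'}k_j=0$ and $X_{j'}x_j=\delta_{jj'}$.*
4. *At $\exp(iH)o$ with $H\in\omega$, one has $h=k_j=iH$ and $x_j=0$.*

*Proof.* **Crossing the walls.** A reduced expression for the longest element of $W$ gives positive systems
$$\Sigma^+=\Sigma_0^+,\ \Sigma_1^+,\ \dots,\ \Sigma_L^+=-\Sigma^+ .$$
Here $\Sigma_l^+$ arises from $\Sigma_{l-1}^+$ by changing the signs of the positive multiples of one simple root. Let $\beta_l$ be the longest of these multiples. Each root of $\Sigma^+$ changes sign exactly once.

Let $N_l$ be the unipotent group of $\Sigma_l^+$, and write $z=\mathbf n_l\exp(h_l)o$ as in Fact 2. Put $U_l=N_{l-1}\cap N_l$ and $Y_l=Y_{\beta_l}$. Then
$$N_{l-1}=U_l\rtimes Y_l,\qquad N_l=U_l\rtimes\theta Y_l,$$
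and likewise for the complexifications. Decompose accordingly:
$$\mathbf n_{l-1}=u_ly_l,\qquad \mathbf n_l=u_l'y_l'.$$
All factors are holomorphic functions of $z\in D$.

Fix $l$. Write $\beta=\beta_l$, $a=e^{\beta(h_{l-1})}$ and $y_l=\exp(v+x)$, with $v\in(\mathfrak g_{\beta/2})_{\mathbb C}$ and $x\in(\mathfrak g_\beta)_{\mathbb C}$. On $M$, Fact 3 and uniqueness of the Iwasawa decomposition give
$$u_l'=u_l,\qquad h_l-h_{l-1}\in\mathbb C\beta^\vee,\qquad e^{\beta(h_l)}=\frac{(a+v^2)^2+x^2}{a}.\tag{2}$$
By the identity theorem, (2) holds on all of $D$. In particular $y_l\exp(h_{l-1})o=y_l'\exp(h_l)o$. The injectivity in Fact 2 then shows that
$$(h_{l-1}(z),y_l(z))\ \text{ determines }\ (h_l(z),y_l'(z)).\tag{3}$$

Since $U_l$ is normal in $N_{l-1}$, we also have
$$\begin{aligned}
h_{l-1}(gz)&=h_{l-1}(z)&&(g\in N_{l-1}),\\
y_l(gz)&=y_l(z)&&(g\in U_l),\\
y_l(gz)&=g\,y_l(z)&&(g\in Y_l).
\end{aligned}\tag{4}$$

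**The coordinates.** Fix $z\in D$ and put $R=R_\beta(\operatorname{Im}h_{l-1}(z))$, so that $a\in S_R$. Let $g=\exp(-u-t)$ with $u\in\mathfrak g_{\beta/2}$ and $t\in\mathfrak g_\beta$. By Fact 2, (2) and (4),
$$\operatorname{Im}h_l(gz)\in\omega\cap(\operatorname{Im}h_{l-1}(z)+\mathbb R\beta^\vee).$$
Hence $e^{\beta(h_l(gz))}\in S_R$. Moreover,
$$y_l(gz)=\exp\big((v-u)+(x-\tfrac12[u,v]-t)\big).$$
By (2), Lemma 1(b) applies with $x_u=x-\frac12[u,v]$. It gives
$$(\sqrt a,v)\in T_{R/2}(\mathfrak g_{\beta/2}),\qquad (a+v^2,x)\in T_R(\mathfrak g_\beta).\tag{5}$$

Define the $l$-th block of coordinates in two parts.

* First list an orthonormal basis of $\mathfrak g_{\beta/2}$. The corresponding $x_j$ are the components of $v$, and $k_j=h_{l-1}$.
* Then list an orthonormal basis of $\mathfrak g_\beta$. The corresponding $x_j$ are the components of $x$, and
$$k_j=h_{l-1}+\tfrac12\big(\log(a+v^2)-\beta(h_{l-1})\big)\beta^\vee .$$

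In the first part, $R_{\beta/2}=R_\beta/2$ and $e^{\beta(k_j)/2}=\sqrt a$. In the second, $\beta(k_j)=\log(a+v^2)$ has imaginary part in $(-R,R)$, so $\operatorname{Im}k_j\in\omega$ and $R_\beta(\operatorname{Im}k_j)=R$. In both cases (5) gives $(k_j,x_j)\in\mathcal T_{\gamma_j}$. List the blocks in the order $l=1,\dots,L$.

**The four properties.** Property 1 follows from (3) by induction on $l$. Property 4 holds because $\mathbf n_l=e$ and $h_l=iH$ at $\exp(iH)o$ for every $l$.

For property 3, the identity $X_jh=0$ is the first line of (4) with $l=1$. Let $j$ belong to block $l$. If $j'$ belongs to a later block, then $X_{j'}$ lies in the Lie algebra of $U_l$, so it annihilates $h_{l-1}$ and $y_l$. Within block $l$, a vector in $\mathfrak g_{\beta/2}$ translates $v$, while a vector in $\mathfrak g_\beta$ fixes $v$ and translates $x$. Both fix $h_{l-1}$. This proves property 3.

For property 2, suppose that $z$ and $\tilde z$ have the same coordinates. By (3) they have the same $h_l$, $y_l$ and $y_l'$ for all $l$. Hence
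$$\mathbf n_{l-1}(\tilde z)\mathbf n_{l-1}(z)^{-1}=u_l(\tilde z)u_l(z)^{-1}=\mathbf n_l(\tilde z)\mathbf n_l(z)^{-1}.$$
This element is independent of $l$, so it lies in $(N_0)_{\mathbb C}\cap(N_L)_{\mathbb C}=\{e\}$. Thus $\tilde z=z$. ∎

*Remark.* Proposition 2 already gives a bounded realization. On $\mathcal T_\gamma$ one has $|\operatorname{Im}x|<\operatorname{Re}e^{\gamma(k)}$. So the functions $e^{\alpha(h)}$, for $\alpha$ simple, together with the functions $e^{\gamma_j(k_j)}+ix_j$, map $D$ injectively into a product of $n$ right half-planes. Uniform squeezing needs coordinates adapted to $\partial\omega$, which we construct next.

## 5. The size of a root direction

The next two lemmas bound the size of $D$ in a root direction from below and from above.

**Lemma 3.** *If $H\in\omega$ and $X\in\mathfrak g_\gamma$ is a unit vector, then $\exp(xX)\exp(iH)o\in D$ for all $x\in\mathbb C$ with $|\operatorname{Im}x|<\rho_\gamma(H)$.*

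*Proof.* Write $H=H_0+\frac s2\gamma^\vee$ with $\gamma(H_0)=0$. The triple $(\gamma^\vee,X,-\theta X)$ defines a homomorphism $SL_2(\mathbb C)\to G_{\mathbb C}$. It maps $SL_2(\mathbb R)$ into $G$ and $SO_2(\mathbb C)$ into $K_{\mathbb C}$, and its image commutes with $\exp(iH_0)$.

Identify $SL_2(\mathbb C)/SO_2(\mathbb C)$ with the ordered pairs of distinct points of $\mathbb P^1$, with base point $(i,-i)$. Up to the factor $\exp(iH_0)$, our point is the image of
$$(z,w)=(x+ie^{is},\,x-ie^{is}).$$
Since $|\operatorname{Im}x|<\cos s$, both $z$ and $\bar w$ lie in the upper half-plane. Their pseudohyperbolic distance is
$$\frac{|z-\bar w|}{|z-w|}=\sqrt{(\operatorname{Im}x)^2+\sin^2s}=\sin s'$$
for some $s'\in[0,R_\gamma(H))$. By two-point homogeneity of the hyperbolic plane, $(z,w)$ is $SL_2(\mathbb R)$-equivalent to $(ie^{is'},-ie^{is'})$. So our point lies in $G\exp\big(i(H_0+\frac{s'}2\gamma^\vee)\big)o\subset D$. ∎

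**Lemma 4.** *Let $H\in\omega$ with $\gamma(H)\ge0$. There is a holomorphic function $f:\mathcal T_\gamma\to\Delta$ such that:*

1. *$x\mapsto f(k,x)$ is injective for each $k$;*
2. *$\partial_xf$ has a holomorphic logarithm with imaginary part in $(-2\pi,2\pi)$;*
3. *$\rho_\gamma(H)\,|\partial_xf(iH,0)|\ge1/25$.*

*Proof.* Put
$$s=\gamma(H),\quad R=R_\gamma(H),\quad\delta=R-s,\quad\rho=\rho_\gamma(H),\quad t=\frac{\sin\delta}{2\rho}.$$
Since $\rho^2=\sin\delta\,\sin(R+s)\ge\sin^2\delta$, we have $0<t\le\frac12$.

**Construction.** The point $H^*=H+\frac\delta2\gamma^\vee$ lies on $\partial\omega$. Choose $\lambda\in\mathfrak a^*$ with $\lambda<\lambda(H^*)$ on $\omega$. Then $\lambda(\gamma^\vee)>0$, and we normalize $\lambda(\gamma^\vee)=2$. The function
$$\ell(k)=\lambda(H^*)+i\lambda(k)$$
has positive real part on $\mathfrak a+i\omega$, and $\ell(iH)=\delta$.

For $(k,x)\in\mathcal T_\gamma$ put
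$$a=e^{\gamma(k)},\qquad q=1+\frac{(x-t)^2}{a^2},\qquad E=\ell(k)+i\log q .$$
By Lemma 1(a), both $a$ and $aq$ lie in the sector $S_{R_\gamma(\operatorname{Im}k)}$. So $q\notin(-\infty,0]$, and $k'=k+\frac12(\log q)\gamma^\vee$ satisfies $\gamma(k')=\log(aq)$. Hence $\operatorname{Im}k'\in\omega$. Since $E=\ell(k')$, we get $\operatorname{Re}E>0$.

Put $E_0=E(iH,0)$ and $\varepsilon=\operatorname{Re}E_0$. The function
$$\Lambda(q)=\frac{\log q}{q-1}=\int_0^1\frac{d\tau}{1+\tau(q-1)}$$
maps $\mathbb C\setminus(-\infty,0]$ into itself. Indeed, it is positive for $q>0$, and otherwise its imaginary part has the sign opposite to that of $\operatorname{Im}q$. We may therefore define
$$f=\frac{x-t}{a}\cdot\frac{\varepsilon^{1/2}\,\Lambda(q)^{1/2}}{(E+\bar E_0)^{1/2}\,(\ell+\bar E_0)^{1/2}} .$$

Squaring gives
$$if^2=\frac{\varepsilon}{\ell+\bar E_0}-\frac{\varepsilon}{E+\bar E_0}.\tag{6}$$
Both denominators have real part greater than $\varepsilon$. So both fractions lie in the disc $|w-\frac12|<\frac12$, and $|f|<1$.

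**Injectivity.** Suppose $f(k,x)=f(k,x')$. By (6), the values of $E$ agree, and hence so do the values of $q$. Thus $x'-t=\pm(x-t)$. For fixed $k$, the function $f$ is odd in $x-t$ and vanishes only at $x=t$. Hence $x'=x$.

**The argument of the derivative.** Differentiating (6) gives
$$f\,\partial_xf=\frac{\varepsilon(x-t)}{a^2q\,(E+\bar E_0)^2},\qquad
\partial_xf=\frac{\varepsilon^{1/2}(\ell+\bar E_0)^{1/2}}{(aq)\,\Lambda(q)^{1/2}\,(E+\bar E_0)^{3/2}}.\tag{7}$$
The four nonconstant factors in the second formula have arguments of modulus less than $\frac\pi4$, $\frac\pi2$, $\frac\pi2$ and $\frac{3\pi}4$. These bounds sum to $2\pi$, which proves assertion 2.

**The size of the derivative.** At $(iH,0)$ we have $q=1+t^2e^{-2is}$. So $|q|\le\frac54$, and
$$\varepsilon=\delta+\arctan\frac{t^2\sin2s}{1+t^2\cos2s}\le\delta+\tfrac43t^2\sin2s .$$
Now $\sin2s\le2\sin R\cos s\le2\sin(R+s)$, so $t^2\sin2s\le\frac12\sin\delta$. Also $\delta\le\frac\pi2\sin\delta$. Therefore $\varepsilon\le\frac52\sin\delta$. From $|f|<1$ and (7),
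$$|\partial_xf(iH,0)|\ge\frac{t}{4\varepsilon|q|}\ge\frac{t}{5\varepsilon}\ge\frac1{25\rho}.\qquad∎$$

## 6. Charts adapted to a point

Let
$$c(\xi)=\sup\{|d\varphi(\xi)|:\ \varphi:D\to\Delta\text{ holomorphic}\}$$
be the infinitesimal Carathéodory metric. It is a seminorm on each tangent space. By the Schwarz lemma, $c(\xi)\le1$ whenever $\xi$ is the derivative at $0$ of a holomorphic map $\Delta\to D$.

**Proposition 5.** *For every $p\in D$ there are an injective holomorphic map $F^p:D\to\Delta^n$ and a basis $\xi^p_1,\dots,\xi^p_n$ of $T_pD$ such that:*

(a) *$c(\xi_j^p)\le1$ for all $j$;*

(b) *$|\det(dF^p(\xi^p_1),\dots,dF^p(\xi^p_n))|\ge25^{-n}$;*

(c) *the function $J^p$ defined by $dF^p_1\wedge\dots\wedge dF^p_n=J^p\nu$ has no zeros, and*
$$|dJ^p(\xi)|\le10n\,|J^p(z)|\,c(\xi)\qquad(z\in D,\ \xi\in T_zD).$$

*Proof.* The group $G$ preserves $c$ and $\nu$. So we may assume that $p=\exp(iH)o$ with $H$ dominant.

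**The flat directions.** We use Auerbach's maximal determinant argument. The set
$$P=\{\lambda\in\mathfrak a^*:\lambda\le1\text{ on }\omega-H\}$$
is compact and has nonempty interior. Choose $\lambda_1,\dots,\lambda_r\in P$ maximizing $|\det(\lambda_1,\dots,\lambda_r)|$. Let $X_1,\dots,X_r\in\mathfrak a$ be the dual basis.

Replacing $\lambda_j$ by $\lambda$ multiplies the determinant by $\lambda(X_j)$. Hence $|\lambda(X_j)|\le1$ for all $\lambda\in P$. By the separation theorem, $H+\tau X_j\in\omega$ for $-1<\tau<1$. It follows that
$$\max_j|\lambda_j(Y)|\le\|Y\|_H\le\sum_j|\lambda_j(Y)|\qquad(Y\in\mathfrak a).\tag{8}$$

**The chart.** For $j\le r$ put $w_j=\lambda_j(h-iH)$, so that $\operatorname{Im}w_j<1$ on $D$. For $j>r$ let $f_j$ be the function of Lemma 4 for $\gamma_j$ and $H$. Define
$$F_j^p=\frac{w_j}{w_j-2i}\quad(j\le r),\qquad F^p_j=f_j(k_j,x_j)\quad(j>r).$$
Then $F^p$ maps $D$ into $\Delta^n$.

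The first $r$ components determine $h$. Suppose that $h$ and the $x_{j'}$ with $j'<j$ are known. Then $k_j$ is known by Proposition 2(1), and $F_j^p$ determines $x_j$ by Lemma 4(1). By Proposition 2(2), $F^p$ is injective.

**The basis.** Let $\xi_j^p$ be the derivative at $\zeta=0$ of the disc
$$\zeta\mapsto\exp(\zeta X_j)p\quad(j\le r),\qquad \zeta\mapsto\exp(\zeta\rho_{\gamma_j}(H)X_j)p\quad(j>r).$$
These discs map $\Delta$ into $D$, by the choice of $X_1,\dots,X_r$ and by Lemma 3. This proves (a).

For $Y\in\mathfrak a$ we have $h(\exp(Y)z)=h(z)+Y$. Together with Proposition 2(3), this shows that the matrix $(X_{j'}F^p_j)$ is triangular at every point of $D$. Its diagonal entries are
$$\frac{2i}{(2+iw_j)^2}\quad(j\le r),\qquad \partial_xf_j(k_j,x_j)\quad(j>r).$$
By Proposition 2(4) and Lemma 4(3), the determinant in (b) has modulus at least $2^{-r}25^{-(n-r)}$. This proves (b), and shows that the $\xi^p_j$ form a basis.

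**The Jacobian.** Let $\mathfrak n$ be the sum of the positive root spaces, and put $\sigma=\sum_{j>r}\gamma_j$. The determinant of $\operatorname{Ad}(\mathbf n\exp h)$ on $(\mathfrak a+\mathfrak n)_{\mathbb C}$ is $e^{\sigma(h)}$. Since $\nu$ is invariant, its value on the vector fields $X_1,\dots,X_n$ is a nonzero constant times $e^{-\sigma(h)}$. Thus
$$J^p=\text{const}\cdot e^{\sigma(h)}\prod_{j\le r}(2+iw_j)^{-2}\prod_{j>r}\partial_xf_j(k_j,x_j).$$
We have $\operatorname{Re}(2+iw_j)>1$ and $\operatorname{Im}h\in\Omega$. By Lemma 4(2), $J^p=\text{const}\cdot e^{\phi}$ with $\phi$ holomorphic and
$$|\operatorname{Im}\phi|<(n-r)\tfrac\pi2+r\pi+2\pi(n-r)\le\tfrac52\pi n .$$
For a holomorphic map $\phi$ into the strip $|\operatorname{Im}\zeta|<w$, the Schwarz lemma gives $|d\phi(\xi)|\le\frac{4w}\pi c(\xi)$. This proves (c). ∎

## 7. Proofs of Theorems A and B

### 7.1. Completeness

Let $d_C$ be the Carathéodory distance, normalized so that the distance from $0$ to $\zeta$ in $\Delta$ is $\operatorname{artanh}|\zeta|$.

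For $z=g\exp(iH)o$ put $\eta(z)=\operatorname{dist}(H,\partial\omega)$. The distance to $\partial\omega$ is concave and $W$-invariant on $\omega$. So Fact 2 gives
$$\eta(z)=\inf_{g\in G}\operatorname{dist}(\operatorname{Im}h(gz),\partial\omega)
=\inf_{g\in G}\ \inf_{|\lambda|=1}\Big(\sup_\omega\lambda-\lambda(\operatorname{Im}h(gz))\Big).$$
Each function in parentheses is the real part of a holomorphic map from $D$ to the right half-plane. By the Schwarz–Pick lemma,
$$|\log\eta(z)-\log\eta(z')|\le2d_C(z,z').$$
Hence any $d_C$-Cauchy sequence lies in $GQ$ for some compact set $Q\subset D$.

The map $F^o$ is a biholomorphism onto an open subset of $\Delta^n$, and
$$d_C(z,z')\ge\tfrac12\max_j|F^o_j(z)-F^o_j(z')|.$$
So some uniform $d_C$-neighbourhood of $Q$ is relatively compact in $D$. Since $G$ acts by isometries, a tail of the sequence lies in a single translate of this neighbourhood. The sequence therefore converges.

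Thus $d_C$ is complete. The Kobayashi distance is continuous and dominates $d_C$, so it is complete too.

### 7.2. Uniform squeezing

Put $\mu(z)=|\nu(\xi_1^z,\dots,\xi_n^z)|^{-1}$. For $p,z\in D$ consider the matrix
$$A(p,z)=\big(dF^p(\xi^z_1),\dots,dF^p(\xi^z_n)\big).$$
Its entries have modulus at most $1$ by Proposition 5(a), and $|\det A(p,z)|=|J^p(z)|/\mu(z)$. Hadamard's inequality and Proposition 5(b) give
$$|J^p(z)|\le n^{n/2}\mu(z),\qquad |J^p(p)|\ge25^{-n}\mu(p)\qquad(p,z\in D).\tag{9}$$

Suppose that $z$ is joined to $p$ by a path of $c$-length at most $1/(20n)$. By Proposition 5(c), both $|J^p|$ and $|J^z|$ change along this path by a factor of at most $e^{1/2}$. Applying (9) to both charts, we get
$$\mu(z)\le25^n|J^z(z)|\le e^{1/2}25^n|J^z(p)|\le e^{1/2}25^nn^{n/2}\mu(p)$$
and
$$|J^p(z)|\ge e^{-1/2}25^{-n}\mu(p).$$
Therefore $|\det A(p,z)|\ge e^{-1}625^{-n}n^{-n/2}$.

Let $\xi=\sum b_j\xi_j^z\in T_zD$. Cramer's rule and Hadamard's inequality give
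$$|b_j|\le\frac{n^{(n-1)/2}\,|dF^p(\xi)|}{|\det A(p,z)|}.$$
Consequently
$$c(\xi)\le\sum_j|b_j|\le C_n|dF^p(\xi)|,\qquad C_n=e\,625^n\,n^{n+1/2}.\tag{10}$$

Let $w\in\mathbb C^n$ with $|w|<1/(20nC_n)$. Starting at $p$, lift the segment $F^p(p)+\tau w$, $0\le\tau\le1$, by $(F^p)^{-1}$ for as long as it stays in $F^p(D)$. While the lift has $c$-length at most $1/(20n)$, its speed is at most $C_n|w|<1/(20n)$, by (10). So its length never reaches $1/(20n)$.

If the segment had a first point outside $F^p(D)$, the lift up to that point would have finite length. It would then converge in $D$ by §7.1, a contradiction. Hence $F^p(D)$ contains the ball of radius $1/(20nC_n)$ about $F^p(p)$.

Set
$$\Phi_p=\frac{F^p-F^p(p)}{2\sqrt n}.$$
Its image lies in $\mathbb B^n$ and contains the ball about $0$ of radius $(40e\,625^nn^{n+2})^{-1}$. Since $n\ge2$, we have $40e\,n^2\le32^n$. So this radius is at least $s_n=(20000n)^{-n}$. This proves Theorem A except for hyperconvexity, which is proved in §7.4.

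### 7.3. Proof of Theorem B

We use the following result [Ye, Theorems 1 and 2(a)]; see also [LSY, DGZ]. A uniformly squeezing bounded domain is pseudoconvex and Bergman complete, and it has a complete Kähler–Einstein metric. Its Carathéodory, Kobayashi, Bergman and Kähler–Einstein metrics are comparable, with constants depending only on the dimension and the squeezing constant.

It therefore suffices to estimate $c$ and $\kappa$. Apply (10) with $z=p$, and note that $|dF^p(\xi)|\le\sqrt n\,c(\xi)$. This gives
$$c(\xi)\asymp\sum_j|b_j|\qquad\text{for }\xi=\sum_j b_j\xi_j^p.$$
For $j\le r$ we have $b_j=\lambda_j(Y)$. The other $b_j$ are the components of the vectors $X_\gamma/\rho_\gamma(H)$. With (8), this is the stated formula for the metrics.

By §7.2, the Euclidean Bergman kernel $K_p$ of $\Phi_p(D)$ satisfies $K_p(0)\asymp1$. The transformation rule reads
$$\kappa=\text{const}_n\cdot(K_p\circ\Phi_p)\,|J^p|^2.\tag{11}$$
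With (9), it gives $\kappa(p)\asymp\mu(p)^2$.

Finally, $|e^{\sigma(iH)}|=1$, and (8) gives $|\det(X_1,\dots,X_r)|\asymp\operatorname{vol}(\omega_H)$. So the evaluation of $\nu$ in the proof of Proposition 5 yields
$$\mu(p)^{-1}\asymp\operatorname{vol}(\omega_H)\prod_{j>r}\rho_{\gamma_j}(H).$$
The normalizing constant here depends on $\mathfrak g$, but only finitely many $\mathfrak g$ occur for each $n$. ∎

### 7.4. Hyperconvexity

Hyperconvexity of uniformly squeezing domains is stated in [Ye, Theorem 2(f)]. In our case Proposition 5(c) gives a short direct proof. Below, $C$ denotes constants depending only on $n$.

Cauchy estimates on $s_n\mathbb B^n$ give $|d\log K_p|\le C$ at $0$. By (11) and Proposition 5(c), $|d\log\kappa(\xi)|\le Cc(\xi)$ for $\xi\in T_pD$. Since $p$ is arbitrary, this holds on all of $D$.

Put $\psi=\log\kappa-\log|J^o|^2$. Then $|d\psi(\xi)|\le Cc(\xi)$, and $i\partial\bar\partial\psi$ is the Bergman metric, which is comparable to $c$. Hence
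$$i\partial\psi\wedge\bar\partial\psi\le C\,i\partial\bar\partial\psi.$$
It follows that $-e^{-\epsilon\psi}$ is plurisubharmonic for small $\epsilon>0$.

Let $V_p=\Phi_p^{-1}(\frac12s_n\mathbb B^n)$. By (11) and the mean value inequality,
$$e^{-\psi(p)}\asymp|\det d(F^o\circ\Phi_p^{-1})(0)|^2\le C\operatorname{vol}F^o(V_p).$$
The set $V_p$ lies within Kobayashi distance $1$ of $p$. Closed Kobayashi balls are compact, by §7.1 and the Hopf–Rinow theorem. So $V_p$ leaves every compact set as $p$ does. Since $F^o(D)$ has finite volume, $\psi(p)\to\infty$.

Thus $-e^{-\epsilon\psi}$ is a bounded plurisubharmonic exhaustion of $D$. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem C

The function $u=\log\kappa$ is smooth, $G$-invariant and strictly plurisubharmonic. We have $\rho_\gamma\le1$, and $\operatorname{vol}(\omega_H)\to0$ as $H\to\partial\omega$. By Theorem B, $u$ is bounded below, and each set $\{u\le t\}$ lies in $GQ_t$ for some compact $Q_t\subset D$.

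Average the $1$-Lipschitz function $\operatorname{dist}(\cdot,\Gamma o)$ on $M$ against a smooth, nonnegative, compactly supported radial kernel of mass one. The result is a smooth $\Gamma$-invariant function $f\ge0$. It is proper on $\Gamma\backslash M$, and its gradient and Hessian are bounded on $M$.

The functions $f\circ g\circ\pi$, for $g\in G$, therefore have uniformly bounded Levi forms on each $Q_t$. Since $\pi$ is equivariant and $u$ is invariant, there is a finite nondecreasing function $A(t)\ge0$ with
$$i\partial\bar\partial(f\circ\pi)\ge-A(t)\,i\partial\bar\partial u\qquad\text{on }\{u\le t\}.$$
Choose a smooth convex function $\chi$ with $\chi'\ge A+1$ on the range of $u$, and put
$$\Psi=f\circ\pi+\chi\circ u .$$
Then $\Psi$ is $\Gamma$-invariant and $i\partial\bar\partial\Psi\ge i\partial\bar\partial u>0$.

On a sublevel set of $\Psi$, both $u$ and $\operatorname{dist}(\pi(\cdot),\Gamma o)$ are bounded. By Fact 1, such a set is compact modulo $\Gamma$. The action of $\Gamma$ on $D$ is properly discontinuous, because $\pi$ is equivariant. So $\Psi$ descends to a continuous exhaustion of the normal complex space $\Gamma\backslash D$.

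If $\Gamma$ acts freely, Grauert's solution of the Levi problem finishes the proof. In general, $\Gamma\backslash D$ is locally a finite quotient, embedded by invariant holomorphic functions $\varphi_1,\dots,\varphi_N$. Locally, $\Psi-\epsilon\sum|\varphi_j|^2$ is invariant and plurisubharmonic for small $\epsilon>0$, so it descends to a plurisubharmonic function. Hence the descended exhaustion is strictly plurisubharmonic. A complex space with a continuous strictly plurisubharmonic exhaustion is Stein, by Narasimhan's theorem; see [FN]. ∎

Suppose that $D$ is rigid in the sense of [BHH], that is, $\operatorname{Aut}(D)=\operatorname{Isom}(M)$. Then the image of $G$ has finite index in $\operatorname{Aut}(D)$. Finite quotients of Stein spaces are Stein, so in this case every quotient of $D$ by a properly discontinuous group of biholomorphisms is Stein.
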